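\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\sL}{\mathscr L}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
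\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks

\title[Homogenization of the dissipative Hofstadter model]
{Periodic homogenization of the dissipative Hofstadter model and the Callan--Freed phase diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a planar quantum particle in the periodic potential $-V_1\cos 2\pi x-V_2\cos 2\pi y$, with magnetic flux $\beta$ per cell and Ohmic friction $\alpha$. Callan and Freed predicted that this model has one phase for each fraction $p/q$, occupying the Ford disc
$$
\alpha q^2+(p-\beta q)^2/\alpha<1 .
$$
We prove this for every positive mass and all $V_1,V_2>0$. Inside the disc, the mobility matrix converges at a power rate to that of a particle with no potential in the reduced flux $\beta-p/q$, and the rescaled velocity has the corresponding Gaussian limit. The fraction $1/0$ gives localization for $\alpha>1$ in every magnetic field. Outside the closed disc, convergence to this mobility at a power rate is impossible. The proof replaces the complex path integral by two dual probability measures, and compares each of them with a mixture of determinantal processes.

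\bigskip
\noindent\textbf{Keywords:} homogenization; dissipative Hofstadter model; Ford circles; log-gas; determinantal process

\medskip
\noindent\textbf{MSC 2020:} 82B26; 60F05; 60G55; 81S40.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CF}, Callan and Freed considered a quantum particle $X=(x,y)$ in a periodic potential and a uniform magnetic field, coupled to an Ohmic bath in the sense of Caldeira and Leggett \cite{CL}. At inverse temperature $L$, a path $X:\T:=\R/L\Z\to\R^2$ has the Euclidean action
$$
\int_0^L\!\big(\pi M|\dot X|^2-V_1\cos2\pi x-V_2\cos 2\pi y\big)\,dt
+\frac\alpha2\int_0^L\!\!\int_\R\frac{|X(t)-X(s)|^2}{(t-s)^2}\,ds\,dt+2\pi i\beta\oint y\,dx .
$$
Here $\alpha>0$ is the friction and $\beta\in\R$ is the flux per cell. Without the potential, the low frequency mobility is $(\alpha I+\beta J)^{-1}$, where
$J:=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
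For coprime integers $p$ and $q\ge0$, including $p/q=1/0$, put
\begin{equation}\label{e:gamma}
\gamma:=\alpha q^2+\frac{(p-\beta q)^2}{\alpha},\qquad
\mu_{p/q}:=q\big(q\alpha I+(q\beta-p)J\big)^{-1}.
\end{equation}
For $q\ge1$, the set $\{\gamma<1\}$ is the Ford disc \cite{Fo} of radius $1/(2q^2)$ that touches the axis $\alpha=0$ at $\beta=p/q$. For $q=0$ it is the half plane $\alpha>1$. From an approximate $SL(2,\Z)$ duality, Callan and Freed predicted that these discs are phases of the model, and that the mobility in the disc of $p/q$ is exactly $\mu_{p/q}$. In other words, on long time scales the periodic potential should act as a uniform magnetic field with flux $-p/q$. The same pattern of discs had been found by Cardy \cite{Ca} for lattice gauge theories with a $\theta$-term.

Our aim is to prove this prediction. {\it We assume only that $\alpha,M,V_1,V_2>0$ and $\beta\in\R$.}

We first define the model. Let $\omega_k:=2\pi k/L$ and $a_k:=\alpha+M\omega_k$. For a signed measure $\nu$ and a continuous function $f$ on $\T$, write
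$$
\nu_k:=\oint e^{i\omega_kt}\,d\nu,\qquad f_k:=\oint e^{i\omega_kt}\,df=-i\omega_k\int_0^Le^{i\omega_kt}f(t)\,dt,\qquad k\ge1 .
$$
If $\nu(\T)=0$ and $f$ is smooth and real, Parseval's identity reads
\begin{equation}\label{e:pars}
2\pi\oint f\,d\nu=2\sum_{k\ge1}k^{-1}\im(\nu_k\bar f_k).
\end{equation}
Under $\Pp_0$, let $x_k,y_k$, $k\ge1$, be independent circular complex Gaussian variables with $\Ee_0|x_k|^2=\Ee_0|y_k|^2=k/a_k$. The time averages of $x$ and $y$ are independent and uniform in $\R/\Z$, so paths are taken modulo integer constants. This is the Gaussian measure given by the real quadratic part of the action, and its paths are continuous. We define $\oint y\,dx=-\oint x\,dy$ by the series \eqref{e:pars}, which converges in $L^2(\Pp_0)$ and almost surely. The model is
\begin{equation}\label{e:model}
\langle H\rangle:=\frac{\Ee_0[H\,\mathcal W]}{\Ee_0[\mathcal W]},\qquad
\mathcal W:=\exp\Big(-2\pi i\beta\oint y\,dx+\int_0^L(V_1\cos2\pi x+V_2\cos2\pi y)\,dt\Big).
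\end{equation}
The denominator is positive by Lemma \ref{l:rep}. With $X_k:=(x_k,y_k)^T$, the {\it mobility matrix} at the Matsubara frequency $\omega_k$ is
$$
\mu_L(\omega_k):=k^{-1}\langle X_kX_k^*\rangle .
$$
If $V_1=V_2=0$, it equals $(a_kI+\beta J)^{-1}$. We say that the model is {\it in the phase $p/q$} if there are $C,\delta>0$ such that, for all $L\ge8$,
\begin{equation}\label{e:phase}
\frac1n\sum_{k=1}^n\big\|\mu_L(\omega_k)-\mu_{p/q}\big\|\le C\Big(\frac nL\Big)^{\delta},\qquad 1\le n\le L .
\end{equation}
For $n=1$ this is convergence at the lowest Matsubara frequency. For $n$ proportional to $L$ it controls the limit in which the temperature tends to zero before the frequency does. We show that {\it the model is in the phase $p/q$ if $\gamma<1$, and is not in this phase if $\gamma>1$.}

\medskip

When $\beta=0$ the coordinates decouple, and the diagram reduces to the localization threshold $\alpha=1$ of Schmid \cite{Sc} and Bulgadaev \cite{Bu}. See \cite{FZw,GHM} for renormalization group arguments, and \cite{PBM} for recent simulations and an account of the debate on this transition. A lattice analogue of that case is the discrete Gaussian chain with inverse square interactions. Kjaer and Hilhorst \cite{KH} solved such a chain at a self-dual point. Fr\"ohlich and Zegarli\'nski \cite{FZ} proved localization at low temperature, and Garban \cite{Ga} proved a Gaussian limit with unrenormalized covariance at high temperature. For $\beta\ne0$, earlier work rests on perturbation theory, instanton expansions, dualities of a discretized model, and exact solutions at special points \cite{CFF,CF,NGC}. We know of no earlier proof of the diagram for the model \eqref{e:model}.

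Three features of our results and method should be pointed out.
\begin{itemize}
\item[(i)] There is no small parameter. Each phase is obtained on its whole disc, for all $M,V_1,V_2$, and all fractions are treated by one argument.
\item[(ii)] The weight in \eqref{e:model} is complex. Expanding only one of the two cosines gives a probability measure. Its integer shifts form a unimodular planar lattice, in which $\gamma$ is the squared length of $(q,p)$. This is an exact form of the duality that exchanges a magnetic field for an oblique metric in string theory \cite{GPR}. Expanding the other cosine gives a dual probability measure. A lower bound on fluctuations under one measure is an upper bound under the other.
\item[(iii)] If $\gamma<1$, the shifts in direction $(q,p)$ form a log-gas which is a Gaussian mixture of determinantal processes. We show that the defect in their variance obeys a coercive elliptic inequality in the hyperbolic disc. The maximum principle then gives the required lower bound, with the sharp constant.
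\end{itemize}

The precise results are Theorems \ref{t:in}, \ref{t:clt} and \ref{t:out}. The following example shows what they give on lines of constant flux.

\begin{example}\label{ex:main}
Let $M,V_1,V_2>0$ be arbitrary.
\begin{itemize}
\item[(i)] If $\alpha>1$, then for every $\beta$ the particle is localized:
$\sup_{L\ge8}\sup_t\langle|X(t)-X(0)|^2\rangle<\infty$.
\item[(ii)] If $\beta=p/q$ and $\alpha<1/q^2$, then $\mu_L(\omega_1)\to\alpha^{-1}I$ as $L\to\infty$. Thus the potential and the magnetic field cancel each other.
\item[(iii)] If $\beta=1/3$, then
$$
\lim_{L\to\infty}\mu_L(\omega_1)=
\begin{cases}
\alpha^{-1}I,&0<\alpha<1/9,\\
(\alpha I+J/3)^{-1},&(3-\sqrt5)/6<\alpha<(3+\sqrt5)/6,\\
0,&\alpha>1 .
\end{cases}
$$
None of these three phases extends beyond the closure of its interval.
\item[(iv)] If $\beta$ is irrational, the model passes through infinitely many phases as $\alpha\to0$.
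\end{itemize}
\end{example}

Section \ref{s:pre} constructs the two probability measures and their integer shifts. Section \ref{s:in} proves homogenization inside the discs, using a variance bound for lattice log-gases. Section \ref{s:out} shows that each phase ends at its Ford circle. The variance bound is proved in Section \ref{s:gas}. Section \ref{s:ex} verifies Example \ref{ex:main} and comments on what is left open.

For vectors, $|\cdot|$ is the Euclidean norm and $f\cdot u:=\sum_jf_ju_j$, without complex conjugation. A star on a vector or matrix denotes the adjoint. For a complex random variable, $\Var Y$ is the mean of $|Y-\Ee Y|^2$. Relative entropy is written $\Ent(\cdot|\cdot)$.

\section{Preliminaries}\label{s:pre}

A change of the time unit replaces $(L,M,V_1,V_2)$ by $(L/c,M/c,cV_1,cV_2)$ and leaves the variables $X_k$ unchanged. Choosing $c\in[1,2]$, we may assume in all proofs that {\it $L=N$ is an even integer and $N\ge8$.} Constants $C,c>0$ may depend on $\alpha,\beta,p,q$ and, locally uniformly, on $M,V_1,V_2$. They never depend on $N$. In this section no condition is imposed on $\gamma$.

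\subsection{Two positive representations}

Put $v:=(q,p)^T$ and, for $k\ge0$,
$$
Q_k:=\begin{pmatrix}a_k+\beta^2/a_k&-\beta/a_k\\-\beta/a_k&1/a_k\end{pmatrix},\qquad \gamma_k:=v^TQ_kv .
$$
The quadratic form of $Q_k$ at $(s,t)$ is $a_k|s|^2+|t-\beta s|^2/a_k$. We have $\det Q_k=1$, $\gamma_0=\gamma$ and $\|Q_k-Q_0\|\le Ck/N$. For sequences $F,G$ in $\C^2$, set
$$
\cQ(F,G):=\re\sum_{k\ge1}k^{-1}G_k^*Q_kF_k,\qquad \cQ(F):=\cQ(F,F),\qquad \cH:=\{F:\cQ(F)<\infty\}.
$$
A pair of measures or differentials is identified with its sequence of coefficients.

Enlarge $\Pp_0$ by an independent signed measure $\nu=\nu^+-\nu^-$, where $\nu^\pm$ are independent Poisson processes on $\T$ of intensity $V_2/2$. Let $\Pp$ be the law of $(x,\nu)$ whose density with respect to $\Pp_0$ is proportional to
\begin{equation}\label{e:P}
\I_{\{\nu(\T)=0\}}\exp\Big(-\sum_{k\ge1}\frac{|\nu_k-\beta x_k|^2}{ka_k}+V_1\int_0^N\cos2\pi x\,dt\Big).
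\end{equation}
The series has finite $\Pp_0$-mean, and the density is bounded. Let $\Pp^*$ be the same law with $V_1$ and $V_2$ exchanged. Both laws are invariant under time translations. So are the expectations \eqref{e:model}. Hence distinct Fourier modes are always uncorrelated. We write
$$
\Psi_k:=(x_k,\nu_k)^T,\qquad \psi_k:=\frac{\nu_k-\beta x_k}{a_k},\qquad \xi_k:=v^TQ_k\Psi_k,\qquad w_k:=q\nu_k-px_k ,
$$
and $dw:=q\,d\nu-p\,dx$. Finally, let
$$
\Theta(F):=\Ee\exp\big(2\cQ(\Psi,F)-\cQ(F)\big).
$$

\begin{lemma}\label{l:rep}
We have $\Ee_0[\mathcal W]>0$. Moreover, the following hold for smooth real $f,g$ on $\T$.
\begin{itemize}
\item[(i)] For bounded measurable $H$ and $G=(0,dg)$,
$$\big\langle H(x)e^{-2\pi i\oint y\,dg}\big\rangle=\Ee\big[H(x)e^{2\cQ(\Psi,G)-\cQ(G)}\big].$$
\item[(ii)] For $F=(df,dg)$, we have $\Theta(F)=\Ee^*\exp\big(2\pi i\oint(g\,dx-f\,d\nu)\big)$.
\item[(iii)] For $s\in\R$ and an interval $I$ of length one, $\Ee e^{s\nu(I)}\le\exp(V_2e^{|s|})$.
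\end{itemize}
\end{lemma}

\begin{proof}
Given $y$, the Poisson average of $e^{2\pi i\oint y\,d\nu}$ is $\exp(V_2\int(\cos2\pi y-1)\,dt)$. Given $(x,\nu)$, the average over $y$ of $e^{2\pi i\oint y\,d(\nu-\beta x-g)}$ is, by \eqref{e:pars},
\begin{equation}\label{e:gauss}
\I_{\{\nu(\T)=0\}}\exp\Big(-\sum_{k\ge1}\frac{|\nu_k-\beta x_k-g_k|^2}{ka_k}\Big).
\end{equation}
Fubini's theorem gives (i) and the positivity of $\Ee_0[\mathcal W]$.

For (ii), make the Cameron--Martin shift $x\mapsto x+f$ in the definition of $\Theta(F)$, and use the two identities above in reverse. This gives
$$
\Theta(F)\,\Ee_0[\mathcal W]=\Ee_0\exp\Big(2\pi i\beta\oint x\,dy+2\pi i\oint g\,dy+\int\big(V_1\cos2\pi(x+f)+V_2\cos2\pi y\big)dt\Big).
$$
Now write $\exp(V_1\int(\cos2\pi(x+f)-1)\,dt)$ as the average of $e^{-2\pi i\oint(x+f)\,d\nu}$, with intensity $V_1/2$. Integrate over $x$ as in \eqref{e:gauss}. The pair $(y,\nu)$ then has the weight of $\Pp^*$, multiplied by $\exp(2\pi i\oint(g\,dy-f\,d\nu))$. This proves (ii). The same computation shows that $\langle H(y)\rangle=\Ee^*H(x)$.

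Inserting $e^{s\nu(I)}$ into the first Poisson average gives $\Ee e^{s\nu(I)}=\langle H(y)\rangle$, where
$$
H(y)=\exp\Big(\frac{V_2}2\int_I\big[(e^s-1)e^{2\pi iy}+(e^{-s}-1)e^{-2\pi iy}\big]dt\Big).
$$
Since $|\langle H(y)\rangle|\le\|H\|_\infty$, we obtain (iii).
\end{proof}

By (ii), $\Theta$ is a characteristic function, so $\Theta\le1$. This is the Gaussian domination familiar for Coulomb gases; cf.\ \cite{FP}. It implies $2\,\Ee\,\cQ(\Psi,F)^2\le\cQ(F)$. Hence $F\mapsto\cQ(\Psi,F)$ extends continuously from smooth $F$ to a map $\cH\to L^2(\Pp)$. By uniform integrability, $\Theta$ is continuous on $\cH$.

\begin{corollary}\label{c:dual}
Let $F,G\in\cH$, and let $(f_k)$ be a scalar sequence with $vf:=(f_kv)_{k\ge1}\in\cH$. Then
\begin{gather}
0<\Theta(F)\le1,\qquad |\Theta(F+G)-\Theta(G)|^2\le2(1-\Theta(F)),\label{e:th1}\\
1-\Theta(vf)\le\sum_{k\ge1}k^{-2}|f_k|^2\,\Ee^*|w_k|^2,\label{e:th2}\\
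\Ee\,\Psi_k\Psi_k^*\le kQ_k^{-1},\qquad \Ee|\xi_k|^2+\Ee^*|w_k|^2=k\gamma_k .\label{e:sum}
\end{gather}
\end{corollary}

\begin{proof}
By continuity it suffices to consider finitely supported sequences. The bounds \eqref{e:th1} hold for every positive characteristic function. Lemma \ref{l:rep}(ii) and \eqref{e:pars} give
\begin{equation}\label{e:vf}
\Theta(vf)=\Ee^*\cos\Big(2\sum_kk^{-1}\im(w_k\bar f_k)\Big),
\end{equation}
and \eqref{e:th2} follows from $1-\cos s\le s^2/2$. For the first part of \eqref{e:sum}, add the inequalities $2\,\Ee\,\cQ(\Psi,F)^2\le\cQ(F)$ for $F$ and $iF$, with $F$ supported on the mode $k$. For the second part, expand \eqref{e:vf} to second order in $s$ for $f_k=s$ and for $f_k=is$, all other modes being zero, and add the results.
\end{proof}

The quantity to be estimated is
$$
\e_k:=k^{-1}\big(\Ee|w_k|^2+\Ee^*|w_k|^2\big).
$$
By \eqref{e:sum} and its version with $V_1,V_2$ exchanged, $\e_k\le2\gamma_k\le C(1+k/N)$.

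\begin{lemma}\label{l:eps}
\begin{itemize}
\item[(i)] We have $\|\mu_L(\omega_k)\|\le C/a_k$ for all $k$. For $k\le N$,
$$
\|\mu_L(\omega_k)-\mu_{p/q}\|\le C\big(\sqrt{\e_k}+k/N\big),\qquad
\e_k\le C\big(\|\mu_L(\omega_k)-\mu_{p/q}\|+k/N\big).
$$
\item[(ii)] Suppose that, for some $\delta\in(0,1]$,
\begin{equation}\label{e:epsum}
\sum_{k\le n}\e_k\le C_1n(n/N)^\delta,\qquad 1\le n\le N .
\end{equation}
Let $1\le\lambda\le N$ and
\begin{equation}\label{e:smooth}
|\phi_k|\le C_1\frac\lambda N\Big(1+\frac{k\lambda}N\Big)^{-4},\qquad k\ge1 .
\end{equation}
Then $\sum_kk\gamma_k|\phi_k|^2\le C$ and $\sum_kk\e_k|\phi_k|^2\le C\lambda^{-\delta}$, with $C$ depending also on $C_1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Differentiating Lemma \ref{l:rep}(i) in $g_k$ and $\bar g_k$ gives
\begin{equation}\label{e:mob}
k\mu_L(\omega_k)=\Ee\begin{pmatrix}|x_k|^2&-x_k\bar\psi_k\\ \psi_k\bar x_k&k/a_k-|\psi_k|^2\end{pmatrix}.
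\end{equation}
By \eqref{e:sum}, both $\Ee|x_k|^2$ and $\Ee|\psi_k|^2$ are at most $k/a_k$. This proves the first bound.

Let $S_k:=k^{-1}\Ee\Psi_k\Psi_k^*$ and $S:=vv^T/\gamma$. Formula \eqref{e:mob} has the form $\mu_L(\omega_k)=\mathcal M_{a_k}(S_k)$, where $\mathcal M_a$ is an invertible affine map depending smoothly on $a>0$. With $s:=q\beta-p$, we have $\alpha\gamma=q^2\alpha^2+s^2$, and so
$$
\mathcal M_\alpha(S)=\frac1\gamma\begin{pmatrix}q^2&qs/\alpha\\-qs/\alpha&q^2\end{pmatrix}=\mu_{p/q}.
$$
Thus, for $k\le N$, the norms $\|\mu_L(\omega_k)-\mu_{p/q}\|$ and $\|S_k-S\|$ are comparable up to errors $O(k/N)$.

The linear map $\Psi_k\mapsto(\xi_k,w_k)$ has determinant $\gamma_k$. For $k\le N$, it and its inverse are uniformly bounded. In these coordinates $S$ becomes ${\rm diag}(\gamma_k^2/\gamma,0)$. By \eqref{e:sum}, $S_k$ becomes a non-negative matrix with diagonal entries $\gamma_k-k^{-1}\Ee^*|w_k|^2$ and $k^{-1}\Ee|w_k|^2$. Its off-diagonal entries are therefore $O(\sqrt{\e_k})$. Both inequalities follow.

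(ii) For $n=2^jN/\lambda$ with $j\ge0$, we have $\sum_{k\le n}k\gamma_k\le C8^j(N/\lambda)^2$ and
$$
\sum_{k\le n}k\e_k\le Cn^2\big[(n/N)^\delta+n/N\big]\le C8^j(N/\lambda)^2\lambda^{-\delta}.
$$
Sum over dyadic blocks, using \eqref{e:smooth}.
\end{proof}

\subsection{Integer shifts}\label{s:shift}

Here $(q,p)$ may be any vector in $\Z^2$. Let $I_j:=[j-1,j)$ and $m_j:=\nu(I_j)$, with indices modulo $N$. Under $\Pp_0$ the $m_j$ are independent, with the even law
$$
\varpi(m)=e^{-V_2}\sum_{n\ge\max(0,-m)}\frac{(V_2/2)^{2n+m}}{n!\,(n+m)!}.
$$
We first make $m_j$ a coordinate that can be shifted, by a special case of Efron's monotonicity \cite{Ef}.

Let $n^\pm$ be the numbers of positive and negative charges in a cell. The law of $n^-$ given net charge $m$ is its law given $m+1$, biased by the increasing function $n^-+m+1$. So $n^-$ decreases stochastically in $m$. By symmetry, $n^+=n^-+m$ increases stochastically. For $m\ge0$, the ratio $\varpi(m)/\varpi(m+1)$ is $2/V_2$ times the mean of $n^+$ given $m+1$, and this mean lies in $[m+1,m+C]$. Hence
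\begin{equation}\label{e:skel}
|\log\varpi(m+1)-\log\varpi(m)|\le C\log(2+|m|),\qquad m\in\Z .
\end{equation}
Generate $n^-$ for all $m$ from one uniform variable by quantiles. Then $n^+$ is also generated by quantiles, so both are monotone in $m$. Place the charges at the first $n^\pm$ points of two independent uniform sequences in $I_j$. We obtain measures $\nu_j^{(m)}$, $m\in\Z$, with the correct conditional laws, such that {\it $\nu_j^{(m+1)}-\nu_j^{(m)}$ is a unit point mass in $I_j$.}

Take these families independent of each other and of $(x,m)$ under $\Pp_0$, and set $\nu=\sum_j\nu_j^{(m_j)}$. The density \eqref{e:P} defines $\Pp$ on this larger space.

For $u\in\Z^N$ with $\sum_ju_j=0$, let $\sigma_u(t):=\int_0^t\sum_ju_j\I_{I_j}(s)\,ds$. This function is periodic and takes integer values at integer times. Define
$$
\theta_u:\ (x,m)\mapsto(x+q\sigma_u,\ m+pu),\qquad \Delta_u:=\Psi\circ\theta_u-\Psi ,
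$$
keeping the families $\nu_j^{(\cdot)}$ fixed. The series
$$
\Phi(t):=2\cQ(\Psi,(0,\delta_t))=2\re\sum_kk^{-1}\psi_ke^{-i\omega_kt}
$$
converges absolutely almost surely, so $\Phi$ is continuous. For a random measure $\kappa$ we read $2\cQ(\Psi,(0,\kappa))$ as $\int\Phi\,d\kappa$. By the Cameron--Martin formula and \eqref{e:P}, we have $\Ee H=\Ee[\rho_u\,H\circ\theta_u]$ for bounded $H$, where
\begin{align}
\log\rho_u&=-2\cQ(\Psi,\Delta_u)-\cQ(\Delta_u)+\sum_j\Lambda_j(u_j),\label{e:rho}\\
\Lambda_j(r)&:=V_1\int_{I_j}\big[\cos2\pi(x(t)+qr(t-j))-\cos2\pi x(t)\big]dt+\log\frac{\varpi(m_j+pr)}{\varpi(m_j)}.\notag
\end{align}
The periodicity of the potential is what makes the last term of \eqref{e:rho} a sum over cells. Since $\theta_{u+u'}=\theta_u\theta_{u'}$, we also have $\rho_{u+u'}=\rho_u\,(\rho_{u'}\circ\theta_u)$.

For $F\in\cH$, let $\Pp^F$ have density $e^{2\cQ(\Psi,F)-\cQ(F)}/\Theta(F)$ with respect to $\Pp$. Let $(e_j)$ be the standard basis of $\R^N$, and let $z_j:=e^{2\pi ij/N}$. For $u=e_i-e_j$,
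\begin{equation}\label{e:sig}
|(\sigma_u)_k|\le|z_i^k-z_j^k|\min(1,N/k).
\end{equation}

\begin{lemma}\label{l:cost}
\begin{itemize}
\item[(i)] If $u=\pm(e_j-e_{j+1})$, then $\Ee[\rho_u+\rho_u^{-1}]\le C$.
\item[(ii)] Let $u=e_i-e_j$ with $i\ne j$, let $\Theta(F)\ge1/2$, and put $E:=\cQ(F+v\,d\sigma_u)$. Then
$$
\Ent\big(\Pp^F\circ\theta_u^{-1}\,\big|\,\Pp\big)\le E+C\big(\sqrt E+\log(2+\cQ(F))\big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ and $F$ be as in (ii). For $G\in\cH$,
\begin{equation}\label{e:tilt}
\Ee^Fe^{2\cQ(\Psi-F,G)}=e^{\cQ(G)}\frac{\Theta(F+G)}{\Theta(F)}\le2e^{\cQ(G)}.
\end{equation}
Since $a_k\ge M\omega_k$, we have
$$
\cQ((0,\delta_s-\delta_t))\le CN\sum_kk^{-2}\big(1-\cos\omega_k(s-t)\big)\le C|s-t| .
$$
So, under $\Pp^F$, the continuous process $t\mapsto2\cQ(\Psi-F,(0,\delta_t))$ has sub-Gaussian increments for the metric $C|s-t|^{1/2}$. By Dudley's inequality \cite[Section 8.1]{Ve}, its oscillation $O_j$ on $I_j$ satisfies $\Pp^F(O_j>r)\le Ce^{-cr^2}$.

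The first component of $\Delta_u-v\,d\sigma_u$ is zero. The second is a sum of two measures, carried by $I_i$ and $I_j$, each with mass zero and total variation at most $2|p|$. Hence $\cQ(\Delta_u-v\,d\sigma_u)\le C$, and $\cQ(F+\Delta_u)\le(\sqrt E+C)^2$. Completing the square in \eqref{e:rho} and using \eqref{e:skel}, we get
\begin{equation}\label{e:cost}
\begin{split}
\log\frac{d\Pp^F}{d\Pp}-\log\rho_u
&=2\cQ(\Psi-F,F+\Delta_u)+\cQ(F+\Delta_u)-\log\Theta(F)-\Lambda_i(1)-\Lambda_j(-1)\\
&\le2\cQ(\Psi-F,F+v\,d\sigma_u)+(\sqrt E+C)^2\\
&\qquad+|p|(O_i+O_j)+C\log(2+|m_i|+|m_j|).
\end{split}
\end{equation}

For (i), take $F=0$. Then $E\le C$ by \eqref{e:sig}. Exponentiate \eqref{e:cost}, and apply H\"older's inequality together with \eqref{e:tilt} and Lemma \ref{l:rep}(iii). This bounds $\Ee\rho_u^{-1}$, while $\Ee\rho_u=1$.

For (ii), the entropy is the $\Pp^F$-mean of the left side of \eqref{e:cost}. By \eqref{e:tilt}, the first term on the right has mean $O(\sqrt E)$. Also $\Ee(d\Pp^F/d\Pp)^2\le4e^{2\cQ(F)}$. So the Cauchy--Schwarz inequality gives $\Ee^Fe^{|m_j|}\le Ce^{\cQ(F)}$, and thus $\Ee^F|m_j|\le C+\cQ(F)$. Jensen's inequality bounds the last term.
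\end{proof}

\section{Homogenization: inside the Ford discs}\label{s:in}

In this section we assume that $\gamma<1$, and we put $\delta:=(1-\gamma)/26$.

\begin{theorem}\label{t:in}
If $\gamma<1$, then \eqref{e:phase} holds with this $\delta$ for all $L\ge8$. Moreover, uniformly in $L\ge8$ and $1\le t\le L/2$,
\begin{equation}\label{e:msd}
\langle(x(t)-x(0))^2\rangle=\frac{q^2}{\pi^2\gamma}\log t+O(1),
\end{equation}
and the same holds for $y$.
\end{theorem}

The second result identifies the whole scaling limit. For $q\ge1$ it is the limit of the model with no potential and with flux $\beta-p/q$.

\begin{theorem}\label{t:clt}
Let $\gamma<1$ and $\varphi\in C_c^\infty(\R;\R^2)$, and put $\hat\varphi(\omega):=\int e^{i\omega t}\varphi(t)\,dt$. As $\lambda\to\infty$ and $L/\lambda\to\infty$,
$$
\Big\langle\exp\Big(2\pi i\int\varphi(t/\lambda)\cdot dX(t)\Big)\Big\rangle\longrightarrow
\exp\Big(-\int_0^\infty\hat\varphi(\omega)^*\mu_{p/q}\,\hat\varphi(\omega)\,\omega\,d\omega\Big).
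$$
\end{theorem}

The proofs use a lower bound for variances in a lattice gas, which we now state. Let
$$
\Omega:=\Big\{\eta\in\{0,1\}^N:\sum_j\eta_j=N/2\Big\},\qquad
\hat u_k:=\sum_ju_jz_j^k,\qquad \cE(u):=\sum_{k\ge1}\frac{e^{-k/N}}k|\hat u_k|^2 .
$$
Let $\eta^j$ be $\eta$ with the entries $j$ and $j+1$ exchanged. For $\zeta$ in the open unit disc, set
$$
c_k(\zeta):=(1-|\zeta|^2)\bar\zeta^{\,k-1},\qquad
b_j^\zeta:=\sum_{k\ge1}c_k(\zeta)z_j^k=\frac{z_j-\zeta}{1-\bar\zeta z_j}+\zeta .
$$
For $4\le\ell\le N$, let $\Gamma_\ell$ be the circle $\{\zeta:N(1-|\zeta|^2)=\ell\}$. On $\Gamma_\ell$,
\begin{equation}\label{e:ck}
\sum_kk|c_k|^2=1,\qquad \sum_kk^2|c_k|^2\le CN/\ell,\qquad\sum_kk^4|c_k|^2\le C(N/\ell)^3 .
\end{equation}

\begin{proposition}\label{p:gas}
Let $0<\gamma<1$ and $h\in\R^N$. Let $\cA$ be a quadratic form on $\R^N$ with
$$
0\le\cA(u)\le\gamma\cE(u)+C_0|u|^2 ,
$$
and let $\bP(\eta)\propto e^{-\cA(\eta)+h\cdot\eta}$ on $\Omega$. With $j(i):=\min\{j\ge i:\eta_j\ne\eta_{j+1}\}$, put
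$$
\mathsf m:=\frac1N\sum_{i=1}^N\bE\Big[(1+j(i)-i)^6\Big(\frac{\bP(\eta^{j(i)})}{\bP(\eta)}+\frac{\bP(\eta)}{\bP(\eta^{j(i)})}\Big)\Big].
$$
Let $4\le\ell\le N$. Suppose that $f^\zeta\in\C^N$ depends continuously on $\zeta\in\Gamma_\ell$, and that $|f^\zeta-b^\zeta|\le C_0\ell^{-1/2}$. Then the average of $\Var_{\bP}(f^\zeta\cdot\eta)$ over $\Gamma_\ell$ is at least
$$
\gamma^{-1}-C\,\mathsf m\,\ell^{-(1-\gamma)/13},
$$
where $C$ depends only on $\gamma$ and $C_0$.
\end{proposition}

This is proved in Section \ref{s:gas}. The next lemma checks its hypotheses in our setting.

\begin{lemma}\label{l:four}
Let $\kappa_j$ be probability measures on $I_j$. For $u\in\R^N$, let $F^u:=\sum_ju_j(q\I_{I_j}dt,\ p\kappa_j)$. Define
$$
\cA(u):=\cQ(F^u),\qquad f_j^\zeta:=\gamma^{-1}\sum_kc_k(\zeta)\,v^TQ_kF_k^{e_j}.
$$
Then the hypotheses of Proposition \ref{p:gas} on $\cA$ and $f^\zeta$ hold, with $C_0$ independent of $N$, $\ell$ and $(\kappa_j)$.
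\end{lemma}

\begin{proof}
Put $g(t):=u_j\kappa_j([j-1,t])$ for $t\in I_j$. Integration by parts gives
$$
\sum_ju_j\int e^{i\omega_kt}\,d\kappa_j=\hat u_k-i\omega_k\int_0^Ne^{i\omega_kt}g(t)\,dt,\qquad \int_0^Ng^2\,dt\le|u|^2 .
$$
The same applies to the uniform measures on the cells. Write $F^u_k=\hat u_kv+r_k$. By Parseval's identities on $\T$ and on $\Z/N\Z$,
\begin{equation}\label{e:sieve}
\sum_k\frac{N|r_k|^2}{k^2}+\sum_k\frac{|\hat u_k|^2}{N(1+k/N)^2}\le C|u|^2 .
\end{equation}
For $k\le N$ we have $\gamma_k\le\gamma e^{-k/N}+Ck/N$ and $\|Q_k\|\le C$. So the $k$-th term of $\cQ(F^u)$ is at most
$$
\frac{\gamma e^{-k/N}}k|\hat u_k|^2+C\Big(\frac{|\hat u_k|^2}N+\frac{N|r_k|^2}{k^2}\Big).
$$
For $k>N$, write $F_k^u=(s_k,t_k)^T$. The $k$-th term is at most $C(|s_k|^2/N+N|t_k|^2/k^2)$. Here $\sum_k|s_k|^2\le q^2N|u|^2$ by Parseval's identity, and $|t_k|\le|p||\hat u_k|+|r_k|$. Summing and using \eqref{e:sieve}, we get the bound on $\cA$.

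Next, for real $u$,
$$
|(f^\zeta-b^\zeta)\cdot u|\le C\sum_k|c_k|\Big(\frac kN|\hat u_k|+\Big(1+\frac kN\Big)|r_k|\Big)
\le C|u|\Big(\sum_k\frac{k^2}N\Big(1+\frac kN\Big)^2|c_k|^2\Big)^{1/2},
$$
by the Cauchy--Schwarz inequality and \eqref{e:sieve}. By \eqref{e:ck}, this is at most $C\ell^{-1/2}|u|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:in}]
(1) We find the lattice gas inside $\Pp$. Let $\mathsf s$ be a configuration with law $\Pp$, and let $\eta$ be uniform on $\Omega$ and independent of $\mathsf s$. Fix $\eta^\circ\in\Omega$ and put $\mathsf s':=\theta_{\eta^\circ-\eta}\mathsf s$. By the defining property of $\rho_u$, the conditional law $\bP$ of $\eta$ given $\mathsf s'$ is proportional to $\rho_{\eta-\eta^\circ}(\mathsf s')$.

Fix $\mathsf s'$. Changing $\eta_j$ from $0$ to $1$ in $\mathsf s=\theta_{\eta-\eta^\circ}\mathsf s'$ raises $m_j$ by $p$. This adds to $\nu$ a measure $p\kappa_j$, where $\kappa_j$ is a probability measure on $I_j$ determined by $\mathsf s'$. If $p=0$, take $\kappa_j$ uniform. Therefore
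\begin{equation}\label{e:aff}
\Psi(\mathsf s)=\Psi(\mathsf s')+F^\eta-F^{\eta^\circ}.
\end{equation}
Every function of $\eta_j\in\{0,1\}$ is affine. So \eqref{e:rho} shows that $\bP(\eta)\propto e^{-\cA(\eta)+h\cdot\eta}$, with $\cA$ as in Lemma \ref{l:four} and with $h$ depending on $\mathsf s'$.

(2) We bound the mean of $\mathsf m$. The cocycle identity gives $\bP(\eta^j)/\bP(\eta)=\rho_{\eta^j-\eta}(\mathsf s)$. Unconditionally, $\mathsf s$ and $\eta$ are independent, and $j(i)-i\ge r$ has probability at most $2^{-r}$. By Lemma \ref{l:cost}(i), the mean of $\mathsf m$ over $\mathsf s'$ is at most $C$.

(3) Let $Y^\zeta:=\gamma^{-1}\sum_kc_k(\zeta)\xi_k$. By \eqref{e:aff}, $Y^\zeta(\mathsf s)-f^\zeta\cdot\eta$ is a function of $\mathsf s'$. So $\Ee|Y^\zeta|^2$ is at least the mean of $\Var_{\bP}(f^\zeta\cdot\eta)$. Average over $\Gamma_\ell$, on which $|c_k|$ is constant, and apply Proposition \ref{p:gas}. This gives
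$$
\sum_k|c_k|^2\,\Ee|\xi_k|^2\ge\gamma-C\ell^{-2\delta}.
$$
On the other hand, $\sum_kk\gamma_k|c_k|^2\le\gamma+C/\ell$ by \eqref{e:ck}. The identity in \eqref{e:sum} now yields
$$
\sum_k|c_k|^2\,\Ee^*|w_k|^2\le C\ell^{-2\delta}.
$$
The condition $\gamma<1$ does not involve $V_1$ and $V_2$. Exchanging them gives the same bound with $\Ee$ in place of $\Ee^*$.

Take $\ell=N/n$ with $1\le n\le N/4$. Then $|c_k|^2=n^{-2}(1-1/n)^{k-1}\ge e^{-1}n^{-2}$ for $k\le n$. Hence $\sum_{k\le n}k\e_k\le Cn^2(n/N)^{2\delta}$. For $N/4<n\le N$ this bound is trivial. Summing over dyadic blocks, we obtain
\begin{equation}\label{e:key}
\sum_{k\le n}\e_k\le Cn(n/N)^{2\delta},\qquad1\le n\le N .
\end{equation}
Lemma \ref{l:eps}(i) and the Cauchy--Schwarz inequality give \eqref{e:phase}.

(4) By Fourier expansion,
$$
\langle(x(t)-x(0))^2\rangle=\frac1{\pi^2}\sum_k\frac{1-\cos\omega_kt}k\,\mu_L(\omega_k)_{11}.
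$$
The terms $k>L$ contribute $O(1)$, since $\|\mu_L(\omega_k)\|\le C/a_k$. By \eqref{e:phase}, we may replace $\mu_L(\omega_k)_{11}$ by $q^2/\gamma$ in the other terms, with total error $O(1)$. Finally, $\sum_{k\le L}k^{-1}(1-\cos\omega_kt)=\log t+O(1)$ for $1\le t\le L/2$. This proves \eqref{e:msd}. The proof for $y$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:clt}]
Write $\varphi=(\varphi_1,\varphi_2)$ and $G:=(0,d\varphi_2(\cdot/\lambda))$. Put
$$
A:=2\pi\int\varphi_1(t/\lambda)\,dx,\qquad B:=2\cQ(\Psi,G).
$$
By Lemma \ref{l:rep}(i), for $s\in\R$,
\begin{equation}\label{e:gen}
\Big\langle\exp\Big(2\pi is\int\varphi(t/\lambda)\cdot dX\Big)\Big\rangle=\Ee\exp\big(s(iA+B)-s^2\cQ(G)\big).
\end{equation}
The variables $x_k$ and $\psi_k$ are linear combinations of $\xi_k$ and $w_k$, with coefficients bounded by a polynomial in $k/N$. So each fixed real linear combination of $A$ and $B$ has the form
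$$
2\re\sum_k\phi_k\xi_k+2\re\sum_k\phi_k'w_k ,
$$
where $\phi$ and $\phi'$ satisfy \eqref{e:smooth}. By \eqref{e:key} and Lemma \ref{l:eps}(ii), the second sum tends to zero in $L^2(\Pp)$. The first sum is $2\cQ(\Psi,vf)$ with $f_k=k\bar\phi_k$, and its Laplace transform at $s$ is $e^{s^2\cQ(vf)}\Theta(svf)$. The same lemma and \eqref{e:th2} show that $\cQ(vf)$ is bounded and that $\Theta(svf)\to1$.

It follows that the covariance of $(A,B)$ is bounded. Along any subsequence on which it converges, $(A,B)$ converges in law to the centered Gaussian vector with the limiting covariance. Also $\Ee e^{2B}\le e^{4\cQ(G)}\le C$, which gives uniform integrability. So \eqref{e:gen} at $s=1$ equals
$$
\exp\big(\tfrac12\Ee(iA+B)^2-\cQ(G)\big)+o(1).
$$
The exponent is the coefficient of $s^2$ in \eqref{e:gen}. Computed from the left side, this coefficient is
$$
-2\pi^2\Big\langle\Big(\int\varphi(t/\lambda)\cdot dX\Big)^2\Big\rangle
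=-\lambda\omega_1\sum_k\lambda\omega_k\,\hat\varphi(\lambda\omega_k)^*\mu_L(\omega_k)\hat\varphi(\lambda\omega_k).
$$
By \eqref{e:phase} and the boundedness of $\mu_L$, replacing $\mu_L(\omega_k)$ by $\mu_{p/q}$ costs $O(\lambda^{-\delta})$. What remains is a Riemann sum, of mesh $\lambda\omega_1\to0$, for the stated integral.
\end{proof}

\section{Sharpness: outside the Ford discs}\label{s:out}

\begin{theorem}\label{t:out}
Suppose that $\gamma>1$. Then there are no constants $C,\delta>0$ for which \eqref{e:phase} holds along a sequence $L\to\infty$.
\end{theorem}

The proof compares the energy and the entropy of a pair of kinks, in the spirit of Thouless \cite{Th}. Choose $v'=(q',p')^T\in\Z^2$ with $qp'-pq'=1$, and let $t_0:=v^TQ_0v'/\gamma$. Since $\det Q_0=1$,
\begin{equation}\label{e:perp}
(v'-t_0v)^TQ_0(v'-t_0v)=1/\gamma .
\end{equation}
In this section $\theta_u$ is the shift of Subsection \ref{s:shift} {\it in the direction $v'$}, while $w$ and $\e_k$ still refer to $v$. For an integer $\ell\in[1,N]$ and $u=e_i-e_j$, define
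$$
F_k:=-t_0(\sigma_u)_k\I_{\{k\le N/\ell\}}\,v,\qquad \Pp_{ij}:=\Pp^F\circ\theta_u^{-1}.
$$
The tilt $F$ removes the component of the shift along $v$ on scales above $\ell$. Fix $\varphi\in C_c^\infty((-1,2))$ with $\varphi=1$ on $[0,1]$, and put
$$
W_{s,\lambda}:=\int\varphi\big((t-s)/\lambda\big)\,dw(t).
$$

\begin{lemma}\label{l:kink}
Assume \eqref{e:epsum}. Let $\ell$ be larger than a suitable constant, and let $i,j$ have cyclic distance at least $N/4$. Then
\begin{gather}
\Pp^F(|W_{s,\lambda}|\ge1/2)\le C\ell^{-\delta/2},\qquad s\in\R,\quad\ell\le\lambda\le N/4,\label{e:noise}\\
\Ent(\Pp_{ij}|\Pp)\le\frac2\gamma\log N+C(\ell)\sqrt{\log N},\label{e:ent}
\end{gather}
where $C$ does not depend on $\ell$.
\end{lemma}

\begin{proof}
By \eqref{e:th2}, \eqref{e:sig} and \eqref{e:epsum},
$$
1-\Theta(F)\le C\sum_{k\le N/\ell}\e_k/k\le C\ell^{-\delta}\le1/2 .
$$
We have $W:=W_{s,\lambda}=2\re\sum_k\phi_kw_k$, with $\phi$ satisfying \eqref{e:smooth}. Thus $W=2\cQ(\Psi,G)$, where $G_k:=k\bar\phi_kQ_k^{-1}(-p,q)^T$. Note that $\cQ(F,G)=0$. Lemma \ref{l:eps}(ii) gives
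$$
\cQ(G)=\sum_kk\gamma_k|\phi_k|^2\le C,\qquad \Ee W^2\le C\ell^{-\delta}.
$$
Since $\Theta\le1$, it follows that $\Ee\cosh W-1\le\Ee[|W|e^{|W|}]\le C\ell^{-\delta/2}$. By \eqref{e:tilt} and \eqref{e:th1},
$$
\big|\Ee^Fe^{\pm W}-\Ee e^{\pm W}\big|=e^{\cQ(G)}\Big|\frac{\Theta(F\pm G)}{\Theta(F)}-\Theta(\pm G)\Big|\le C\ell^{-\delta/2}.
$$
Hence $\Ee^F\cosh W-1\le C\ell^{-\delta/2}$, which implies \eqref{e:noise}.

By \eqref{e:perp} and \eqref{e:sig},
$$
\cQ(F+v'd\sigma_u)\le\sum_{k\le N/\ell}\Big(\frac1\gamma+\frac{Ck}N\Big)\frac{|z_i^k-z_j^k|^2}k+C(1+\log\ell)\le\frac2\gamma\log N+C(\ell).
$$
In the last step we used that the partial sums of $\sum_k(z_i\bar z_j)^k/k$ are bounded, since $|z_i-z_j|\ge1$. Also $\cQ(F)\le C\log N$. Now \eqref{e:ent} follows from Lemma \ref{l:cost}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:out}]
Suppose that \eqref{e:phase} holds along a sequence. We may take $\delta\le1$. By Lemma \ref{l:eps}(i), \eqref{e:epsum} holds along this sequence.

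(1) Fix a multiple $B$ of $4$ so large that $1-\log16/\log B>1/\gamma$. Then fix $\ell$ so large that Lemma \ref{l:kink} applies and the right side of \eqref{e:noise} is at most $\log2/(B\log B)$. Let $r_0$ be the largest integer with $\ell B^{r_0}\le N/4$. Choose digits $d_r,d_r'$, $0\le r<r_0$, independently and uniformly in $\mathcal D:=\{0,4,\dots,B-4\}$. Put
$$
i:=1+\sum_rd_r\ell B^r,\qquad j:=1+\frac N2+\sum_rd_r'\ell B^r .
$$
Given the digits, draw a configuration $\mathsf s$ from $\Pp_{ij}$. Let $\mathcal I$ be the mutual information of the digits and $\mathsf s$. It is at most the average of $\Ent(\Pp_{ij}|\Pp)$. So \eqref{e:ent} gives
\begin{equation}\label{e:up}
\mathcal I\le\frac2\gamma\log N+O(\sqrt{\log N}).
\end{equation}

(2) We recover the digits from $\mathsf s$, starting with the highest. Suppose that $d_{r'}$ is known for $r'>r$. Put $\lambda:=\ell B^r$ and $s:=\sum_{r'>r}d_{r'}\ell B^{r'}$. The cell $I_i$ lies in $[s+d_r\lambda,s+(d_r+1)\lambda]$. The shift $\theta_u$ adds to $dw$ a measure of mass $qp'-pq'=1$ on $I_i$ and a measure of mass $-1$ on $I_j$. Hence
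$$
W_{s+d\lambda,\lambda}\circ\theta_u=W_{s+d\lambda,\lambda}+\I_{\{d=d_r\}},\qquad d\in\mathcal D .
$$
By \eqref{e:noise}, outside an event of probability $\log2/\log B$, the digit $d_r$ is the only $d\in\mathcal D$ with $|W_{s+d\lambda,\lambda}(\mathsf s)|\ge1/2$.

Fano's inequality \cite[Section 2.10]{CT} bounds the conditional entropy of a variable with at most $B$ values by $\log2+P_e\log B$, where $P_e$ is the error probability of any estimator. So the entropy of $d_r$, given $\mathsf s$ and the higher digits, is at most $\log4$. The same holds for $d_r'$. Each digit has entropy $\log(B/4)$, so the chain rule yields
$$
\mathcal I\ge2r_0\log(B/16)=2\Big(1-\frac{\log16}{\log B}\Big)\log N-O(1).
$$
For large $N$ this contradicts \eqref{e:up}.
\end{proof}

\section{A variance bound for lattice log-gases}\label{s:gas}

It remains to prove Proposition \ref{p:gas}. We start from the determinantal gas, which corresponds to $\gamma=1$. Free fermions were used at the critical point of the zero field model in \cite{GHM}, and at special points of the critical circles in \cite{CF}.

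\subsection{The determinantal case}

In this subsection $z_1,\dots,z_N$ may be any distinct points of the unit circle. For $h\in\R^N$, let
$$
\mathbf D_h(\eta):=\frac{\mathcal V(\eta)e^{h\cdot\eta}}{\tau(h)},\qquad
\mathcal V(\eta):=\prod_{i<j}|z_i-z_j|^{2\eta_i\eta_j},\qquad\eta\in\Omega,
$$
where $\tau(h)$ is the normalizing constant. Define
$$
T(\zeta,h):=\Var_{\mathbf D_h}(b^\zeta\cdot\eta),\qquad U:=-\log T,\qquad
\nabla:=\sum_jb_j^\zeta\,\partial_{h_j},\qquad \sL:=(1-|\zeta|^2)^2\partial_\zeta\partial_{\bar\zeta}.
$$
Thus $T=\nabla\bar\nabla\log\tau$, and $\sL$ is a multiple of the hyperbolic Laplacian. The next lemma relates derivatives in $h$ to derivatives in $\zeta$. Its computation in $h$ is a form of the Toda equation for Toeplitz determinants \cite{AvM}. The link between such variances and recurrence coefficients is also central in \cite{BD}. We give a direct proof.

\begin{lemma}\label{l:toda}
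We have $\Var_{\mathbf D_h}(f\cdot\eta)\le|f|^2$ for all $f\in\C^N$. Moreover $0<T\le1$, and $D:=\sL U$ satisfies
\begin{equation}\label{e:toda}
D\ge0,\qquad\nabla\bar\nabla U=D-2(1-T),\qquad|\nabla U|^2\le2(1-T)D .
\end{equation}
\end{lemma}

\begin{proof}
(1) Let the columns of $\Pi$ be an orthonormal basis of the span of the vectors $(e^{h_j/2}z_j^r)_j$, $0\le r<N/2$. Let $Z:={\rm diag}(f)$. By the Cauchy--Binet formula,
$$
\tau(h+tf+s\bar f)=\tau(h)\det\big(\Pi^*e^{tZ+sZ^*}\Pi\big).
$$
For small complex $t,s$, consider the idempotents
$$
P:=e^{tZ}\Pi\big(\Pi^*e^{tZ+sZ^*}\Pi\big)^{-1}\Pi^*e^{sZ^*},\qquad P':=1-P ,
$$
and put $H:=P'ZP$ and $\tilde H:=PZ^*P'$. Direct differentiation gives
$$
\partial_tP=H,\qquad\partial_sP=\tilde H,\qquad\partial_t\log\tau=\tr(ZP),\qquad\partial_s\partial_t\log\tau=\tr(H\tilde H).
$$
At $t=s=0$, $P$ is an orthogonal projection and $\tilde H=H^*$. With the Hilbert--Schmidt norm $\|\cdot\|_2$, we obtain
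\begin{equation}\label{e:hs}
\Var_{\mathbf D_h}(f\cdot\eta)=\|P'\,{\rm diag}(f)\,P\|_2^2\le|f|^2 .
\end{equation}

(2) We reduce the other claims to $\zeta=0$. A M\"obius automorphism $g$ of the disc satisfies $|g(z)-g(z')|^2=|g'(z)||g'(z')||z-z'|^2$. So replacing each $z_j$ by $g(z_j)$ amounts to translating $h$. The vector $b^{g(\zeta)}$ for the new points equals $b^\zeta$ up to a factor of modulus one and an additive constant. Neither affects $T$, $\nabla\bar\nabla U$ or $|\nabla U|$, because $\sum_j\eta_j$ is fixed. Since $\sL$ is M\"obius invariant, we may take $\zeta=0$. From now on, $Z:={\rm diag}(z_j)$, which is unitary.

(3) At $t=s=0$, the operator $H$ has rank at most one, since multiplication by $z$ raises degrees by one. It is non-zero because $b^0\cdot\eta$ is not constant, and it is a contraction. So $H=\sqrt T\,\mathsf e\,\mathsf f^*$ with $0<T\le1$, for unit vectors $\mathsf e\in{\rm ran}\,P'$ and $\mathsf f\in{\rm ran}\,P$. Put $Z_0:=PZP$ and $Z_1:=P'ZP'$, and write
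$$
Z_1\mathsf e=s_1\mathsf e+\mathsf e',\qquad Z_0^*\mathsf f=\bar s_0\mathsf f+\mathsf f',\qquad \mathsf e'\perp\mathsf e,\quad\mathsf f'\perp\mathsf f .
$$
Then
\begin{equation}\label{e:orth}
Z_1H\pm HZ_0=\sqrt T\,\big((s_1\pm s_0)\,\mathsf e\,\mathsf f^*+\mathsf e'\mathsf f^*\pm\mathsf e\,(\mathsf f')^*\big),
\end{equation}
and the three terms are orthogonal in the Hilbert--Schmidt inner product.

By \eqref{e:hs}, $T(\zeta,h)=(1-|\zeta|^2)^2\|\sum_k\bar\zeta^{\,k-1}P'Z^kP\|_2^2$. With $H_2:=P'Z^2P=Z_1H+HZ_0$, we get at $\zeta=0$
\begin{equation}\label{e:D}
D=2-\frac{\|H_2\|_2^2}T+\frac{|\tr(H_2H^*)|^2}{T^2}=2-|\mathsf e'|^2-|\mathsf f'|^2\ge0 .
\end{equation}

(4) For general $t,s$, we have $T=\tr(H\tilde H)$, $H^2=\tilde H^2=0$, and
$$
\partial_tH=Z_1H-HZ_0,\qquad\partial_t\tilde H=\partial_sH=H\tilde H-\tilde HH .
$$
Hence $\partial_tT=\tr((\partial_tH)\tilde H)$. Also
$$
P'(\partial_t\partial_sH)P=P'\big(H\,\partial_t\tilde H-(\partial_t\tilde H)H\big)P=-2H\tilde HH .
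$$
At $t=s=0$ we have $\partial_s\tilde H=(\partial_tH)^*$. Therefore
$$
\nabla T=T(s_1-s_0),\qquad\nabla\bar\nabla T=\|Z_1H-HZ_0\|_2^2-2T^2 .
$$
By \eqref{e:orth}, $\nabla\bar\nabla\log T=|\mathsf e'|^2+|\mathsf f'|^2-2T$. Together with \eqref{e:D}, this is the identity in \eqref{e:toda}.

(5) The vectors $Z\mathsf f=Z_0\mathsf f+\sqrt T\,\mathsf e$ and $Z\mathsf e=PZ\mathsf e+s_1\mathsf e+\mathsf e'$ are orthonormal. Hence
$$
T|s_1|^2\le|Z_0\mathsf f|^2|PZ\mathsf e|^2=(1-T)(1-|s_1|^2-|\mathsf e'|^2).
$$
This means $|s_1|^2\le(1-T)(1-|\mathsf e'|^2)$. The same argument for $Z^*\mathsf e$ and $Z^*\mathsf f$ gives $|s_0|^2\le(1-T)(1-|\mathsf f'|^2)$. So $|\nabla U|^2=|s_1-s_0|^2\le2(1-T)D$.
\end{proof}

\subsection{The case $\gamma<1$}

We return to $z_j=e^{2\pi ij/N}$. Constants now depend only on $\gamma$ and $C_0$.

\begin{proof}[Proof of Proposition \ref{p:gas}]
(1) {\it A Gaussian mixture.} For real $u$, $\cE(u)=-\sum_{i,j}u_iu_j\log|1-e^{-1/N}z_i\bar z_j|$. For $i\ne j$,
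$$
\log|1-e^{-1/N}z_i\bar z_j|=-\frac1{2N}+\log|z_i-z_j|+r_{ij},\qquad
r_{ij}:=\frac12\log\Big(1+\frac{4\sinh^2(1/(2N))}{|z_i-z_j|^2}\Big).
$$
The sums $\sum_{j\ne i}r_{ij}$ are bounded. So $\mathcal R(u):=\sum_{i\ne j}r_{ij}u_iu_j$ satisfies $|\mathcal R(u)|\le C|u|^2$, and $\mathcal V\propto e^{-\cE-\mathcal R}$ on $\Omega$. For a large enough constant $C_2$, define a symmetric matrix $K$ by
\begin{equation}\label{e:K}
\tfrac12u\cdot Ku:=\cE(u)+\mathcal R(u)-\cA(u)+C_2|u|^2\ \ge\ (1-\gamma)\cE(u)+|u|^2 .
\end{equation}
As $|\eta|^2$ is constant on $\Omega$, we have $\bP(\eta)\propto\mathcal V(\eta)\exp(\frac12\eta\cdot K\eta+h\cdot\eta)$.

We now apply the Hubbard--Stratonovich transformation. Let $\chi:=K\eta+\mathcal N$, where $\mathcal N$ is centered Gaussian with covariance $K$ and independent of $\eta$. Write $\bE$ for the joint expectation. The joint density of $(\eta,\chi)$ is proportional to
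$$
\mathcal V(\eta)\exp\big((h+\chi)\cdot\eta-\tfrac12\chi\cdot K^{-1}\chi\big).
$$
So $\eta$ has law $\mathbf D_{h+\chi}$ given $\chi$, and $\chi$ has density $\varrho(\chi)\propto\tau(h+\chi)e^{-\chi\cdot K^{-1}\chi/2}$.

For $f\in\C^N$, put $\mathcal J(f):=f^*K^{-1}f\le|f|^2$. Applying \eqref{e:K} to real and imaginary parts gives $u^*Ku\ge(1-\gamma)\sum_{k\ge1}k^{-1}e^{-k/N}|\hat u_k|^2$ for $u\in\C^N$. Since $b^\zeta\cdot u=\sum_kc_k\hat u_k$, the Cauchy--Schwarz inequality yields, for $\zeta\in\Gamma_\ell$,
\begin{equation}\label{e:J}
(1-\gamma)\mathcal J(b^\zeta)\le\sum_kke^{k/N}|c_k|^2=\frac{e^{1/N}(1-|\zeta|^2)^2}{(1-e^{1/N}|\zeta|^2)^2}
\le e^{1/N}\Big(\frac\ell{\ell-2}\Big)^2\le\min\Big(6,\,1+\frac C\ell\Big).
\end{equation}

(2) {\it An elliptic inequality.} Evaluate $T,U,D$ at $(\zeta,h+\chi)$, and set
$$
R:=e^U-1=\frac{1-T}T,\qquad\mathsf r(\zeta):=\bE R,\qquad\mathsf d(\zeta):=\bE[e^UD].
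$$
For fixed $N$ and $h$, the function $R$ and its derivatives grow at most exponentially in $\chi$, locally uniformly in $\zeta$. As $\varrho$ has Gaussian decay, we may differentiate under $\bE$ and integrate by parts. Since $\sL e^U\ge e^U\sL U$, we have $\sL\mathsf r\ge\mathsf d$. We claim that
\begin{equation}\label{e:coer}
\sL\mathsf r\ge\mathsf d\ge\frac{1-\gamma}{12}\,\mathsf r\qquad\text{on }\{N(1-|\zeta|^2)\ge4\}.
\end{equation}
By \eqref{e:toda},
$$
\nabla\bar\nabla R\le3e^UD-2R,\qquad|\nabla R|^2\le2R\,e^UD .
$$
Let $\Sigma:=\nabla\log\varrho$, so that $\nabla\bar\Sigma=T-\mathcal J(b^\zeta)$. Two integrations by parts give
$$
\mathsf x:=\bE[\bar\Sigma\,\nabla R]=-\bE[\nabla\bar\nabla R]\ge2\mathsf r-3\mathsf d,\qquad
\bE[R|\Sigma|^2]=\bE\big[R(\mathcal J(b^\zeta)-T)\big]-\mathsf x .
$$
If $\mathsf d\ge\mathsf r/3$, then \eqref{e:coer} holds. Otherwise $\mathsf x>\mathsf r>0$, and so $\bE[R|\Sigma|^2]\le\mathcal J(b^\zeta)\,\mathsf r$. We apply the Cauchy--Schwarz inequality, as in the Bogoliubov inequality used by Mermin and Wagner \cite{MW}:
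$$
\mathsf r^2\le\mathsf x^2\le2\mathsf d\;\bE[R|\Sigma|^2]\le2\mathcal J(b^\zeta)\,\mathsf r\,\mathsf d .
$$
By \eqref{e:J}, this gives \eqref{e:coer} in the second case too.

Let $\bar{\mathsf r}(\ell)$ be the average of $\mathsf r$ over $\Gamma_\ell$. As a radial function of $\zeta$, it satisfies $\sL\bar{\mathsf r}\ge(1-\gamma)\bar{\mathsf r}/12$. For $\delta_0:=(1-\gamma)/13$,
$$
\sL(1-|\zeta|^2)^{-\delta_0}=(\delta_0+\delta_0^2|\zeta|^2)(1-|\zeta|^2)^{-\delta_0}\le\frac{1-\gamma}{12}(1-|\zeta|^2)^{-\delta_0}.
$$
The maximum principle in the disc bounded by $\Gamma_4$ gives
\begin{equation}\label{e:decay}
\bar{\mathsf r}(\ell)\le(4/\ell)^{\delta_0}\,\bar{\mathsf r}(4),\qquad4\le\ell\le N .
\end{equation}

(3) {\it The boundary value.} Let $\zeta\in\Gamma_4$, and let $z_i$ be a site nearest to $\zeta$. For $i\le j<i+N$,
$$
|b_j^\zeta-b_{j+1}^\zeta|=\frac{(1-|\zeta|^2)|z_j-z_{j+1}|}{|z_j-\zeta||z_{j+1}-\zeta|}\ge c(1+j-i)^{-2}.
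$$
Put $\lambda_j:=\mathbf D_{h+\chi}(\eta^j)/\mathbf D_{h+\chi}(\eta)$. Conditioning on the unordered pair $\{\eta,\eta^j\}$ can only reduce the mean variance. Thus
$$
T\ge|b_j^\zeta-b_{j+1}^\zeta|^2\ \bE\Big[\I_{\{\eta_j\ne\eta_{j+1}\}}\frac{\lambda_j}{(1+\lambda_j)^2}\,\Big|\,\chi\Big].
$$
Multiply by $(1+j-i)^{-2}$, sum over $j$, and keep only the term $j=j(i)$ inside the expectation. Jensen's inequality then gives
$$
T^{-1}\le C\,\bE\big[(1+j(i)-i)^6(\lambda_{j(i)}+\lambda_{j(i)}^{-1})\,\big|\,\chi\big].
$$
With $u:=\eta^j-\eta$, we have
$$
\lambda_j=\frac{\bP(\eta^j)}{\bP(\eta)}\exp\big(u\cdot\mathcal N-\tfrac12u\cdot Ku\big).
$$
Here $u\cdot Ku\le C$, because $\cA\ge0$ and $\cE(e_j-e_{j+1})\le C\sum_kkN^{-2}e^{-k/N}\le C$. Integrate over $\mathcal N$ and $\eta$, and then average over $\Gamma_4$. We obtain
\begin{equation}\label{e:bdry}
\bar{\mathsf r}(4)\le C\,\mathsf m .
\end{equation}

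(4) {\it Removing the conditioning.} Let $\zeta\in\Gamma_\ell$ and $Y:=f^\zeta\cdot\eta$. By Lemma \ref{l:toda} and the bound $1-T\le R$,
$$
\bE\Var(Y|\chi)\ge\bE T-2|f^\zeta-b^\zeta|\ge1-\mathsf r(\zeta)-C\ell^{-1/2}.
$$
The variable $Y':=f^\zeta\cdot K^{-1}\chi$ is a function of $\chi$. It equals $Y$ plus independent noise of variance $\mathcal J(f^\zeta)$. Therefore
$$
\bE\Var(Y|\chi)\le\Var\big(Y-(1-\gamma)Y'\big)=\gamma^2\Var Y+(1-\gamma)^2\mathcal J(f^\zeta).
$$
We have $\mathcal J(f^\zeta)^{1/2}\le\mathcal J(b^\zeta)^{1/2}+C_0\ell^{-1/2}$. By \eqref{e:J}, the last term above is at most $1-\gamma+C\ell^{-1/2}$. Combining the two bounds,
$$
\gamma^2\Var_{\bP}(f^\zeta\cdot\eta)\ge\gamma-\mathsf r(\zeta)-C\ell^{-1/2}.
$$
Average over $\Gamma_\ell$ and use \eqref{e:decay} and \eqref{e:bdry}. Since $\mathsf m\ge2$ and $\delta_0<1/2$, the proposition follows.
\end{proof}

\section{Examples and comments}\label{s:ex}

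\subsection{Examples}

\begin{proof}[Proof of Example \ref{ex:main}]
(i) For $p/q=1/0$ we have $\gamma=1/\alpha<1$, and the coefficient in \eqref{e:msd} vanishes. For $|t|\le1$, use the Fourier series in step (4) of the proof of Theorem \ref{t:in} and the bound $\|\mu_L(\omega_k)\|\le C/a_k$.

(ii) Here $\gamma=\alpha q^2<1$ and $\mu_{p/q}=\alpha^{-1}I$.

(iii) For the fractions $1/3$, $0/1$ and $1/0$, the values of $\gamma$ are $9\alpha$, $\alpha+1/(9\alpha)$ and $1/\alpha$. Apply Theorems \ref{t:in} and \ref{t:out}.

(iv) By Hurwitz's theorem (see \cite{Fo}), infinitely many fractions satisfy $|\beta-p/q|<1/(\sqrt5\,q^2)$. For each of them, $\gamma<9/10$ at $\alpha=1/(2q^2)$.
\end{proof}

\subsection{Comments on the phase diagram}

\begin{remark}
With $z:=\beta+i\alpha$, we have $\gamma=|qz-p|^2/\im z$. So the modular group permutes the discs by changing the basis of the lattice of shifts. The approximate duality of \cite{CF} is not used in the proof. Since $\det Q_0=1$, two independent integer vectors cannot both have $\gamma<1$, so the discs are disjoint. In the standard fundamental domain they occupy the part $\alpha>1$, which is the fraction $3/\pi$ of its hyperbolic area.
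\end{remark}

\begin{remark}
We do not determine the mobility on the circles $\gamma=1$, where it is expected to depend on the strength of the potential \cite{CFF,CF}. In the curvilinear triangles between the closed discs, Theorem \ref{t:out} excludes every phase $p/q$ in the sense of \eqref{e:phase}. It does not identify the limit there, and it does not exclude convergence slower than every power. Finally, all our statements concern imaginary time, and the exponent $\delta$ in Theorem \ref{t:in} is not meant to be optimal.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AvM} M. Adler and P. van Moerbeke, Integrals over classical groups, random permutations, Toda and Toeplitz lattices, {\it Comm. Pure Appl. Math.} {\bf 54} (2001), 153--205.

\bibitem{BD} J. Breuer and M. Duits, Central limit theorems for biorthogonal ensembles and asymptotics of recurrence coefficients, {\it J. Amer. Math. Soc.} {\bf 30} (2017), 27--66.

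\bibitem{Bu} S. A. Bulgadaev, Phase diagram of a dissipative quantum system, {\it JETP Lett.} {\bf 39} (1984), 315.

\bibitem{CL} A. O. Caldeira and A. J. Leggett, Quantum tunnelling in a dissipative system, {\it Ann. Physics} {\bf 149} (1983), 374--456.

\bibitem{CFF} C. G. Callan, A. G. Felce and D. E. Freed, Critical theories of the dissipative Hofstadter model, {\it Nuclear Phys. B} {\bf 392} (1993), 551; arXiv:hep-th/9202085.

\bibitem{CF} C. G. Callan and D. Freed, Phase diagram of the dissipative Hofstadter model, {\it Nuclear Phys. B} {\bf 374} (1992), 543; arXiv:hep-th/9110046.

\bibitem{Ca} J. L. Cardy, Duality and the $\theta$ parameter in Abelian lattice models, {\it Nuclear Phys. B} {\bf 205} (1982), 17--26.

\bibitem{CT} T. M. Cover and J. A. Thomas, {\it Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{Ef} B. Efron, Increasing properties of P\'olya frequency functions, {\it Ann. Math. Statist.} {\bf 36} (1965), 272--279.

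\bibitem{FZw} M. P. A. Fisher and W. Zwerger, Quantum Brownian motion in a periodic potential, {\it Phys. Rev. B} {\bf 32} (1985), 6190.

\bibitem{Fo} L. R. Ford, Fractions, {\it Amer. Math. Monthly} {\bf 45} (1938), 586--601.

\bibitem{FP} J. Fr\"ohlich and Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, {\it Comm. Math. Phys.} {\bf 59} (1978), 235--266.

\bibitem{FZ} J. Fr\"ohlich and B. Zegarli\'nski, The phase transition in the discrete Gaussian chain with $1/r^2$ interaction energy, {\it J. Stat. Phys.} {\bf 63} (1991), 455--485.

\bibitem{Ga} C. Garban, Invisibility of the integers for the discrete Gaussian chain via a Caffarelli--Silvestre extension of the discrete fractional Laplacian, arXiv:2312.04536.

\bibitem{GPR} A. Giveon, M. Porrati and E. Rabinovici, Target space duality in string theory, {\it Phys. Rep.} {\bf 244} (1994), 77--202.

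\bibitem{GHM} F. Guinea, V. Hakim and A. Muramatsu, Diffusion and localization of a particle in a periodic potential coupled to a dissipative environment, {\it Phys. Rev. Lett.} {\bf 54} (1985), 263.

\bibitem{KH} K. H. Kjaer and H. J. Hilhorst, The discrete Gaussian chain with $1/r^n$ interactions: exact results, {\it J. Stat. Phys.} {\bf 28} (1982), 621--632.

\bibitem{MW} N. D. Mermin and H. Wagner, Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models, {\it Phys. Rev. Lett.} {\bf 17} (1966), 1133.

\bibitem{NGC} E. Novais, F. Guinea and A. H. Castro Neto, Fixed points of the dissipative Hofstadter model, {\it Phys. Rev. Lett.} {\bf 94} (2005), 170401; arXiv:cond-mat/0502363.

\bibitem{PBM} N. Paris, O. Bouverot-Dupuis and C. Mora, A discrete realization of the boundary sine-Gordon model and the Schmid transition, arXiv:2611.14637.

\bibitem{Sc} A. Schmid, Diffusion and localization in a dissipative quantum system, {\it Phys. Rev. Lett.} {\bf 51} (1983), 1506.

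\bibitem{Th} D. J. Thouless, Long-range order in one-dimensional Ising systems, {\it Phys. Rev.} {\bf 187} (1969), 732.

\bibitem{Ve} R. Vershynin, {\it High-Dimensional Probability}, Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
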